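# Weighted Linear Matroid Intersection with Real Weights in Subcubic Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Weighted linear matroid intersection asks for a heaviest set of columns that is a base of each of two matrices with $n$ columns. For real weights, the best known bound in terms of $n$ is $O(n^{\omega+1})$ operations, which is at least cubic whatever the exponent $\omega$ of matrix multiplication. We give a Las Vegas algorithm that performs $O(n^{2.545})$ operations in expectation, independently of the weights. It combines three ingredients: (1) a scaling method that pivots only $O(n\log n)$ times per scale, (2) a representation of the tableaux in which rank-one updates are postponed and then applied together by fast matrix multiplication, and (3) a recursion that handles the largest weights on a small block of an inverse matrix, so that only polylogarithmically many integer problems of full size are solved. The exponent is also smaller than the best one known for polynomially bounded integer weights.

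## 1 Introduction

In weighted linear matroid intersection, one is given two $r\times n$ matrices whose columns are indexed by the same weighted set. The goal is to find a heaviest set of $r$ indices that gives a nonsingular submatrix in both. The problem contains weighted bipartite matching and optimal arborescences, and it is a basic tool in the structural analysis of engineering systems [17, 21].

Polynomial algorithms have been known since the work of Edmonds [4] and Lawler [15]. They perform $r$ augmentations, and each of them may exchange a large part of the current solution and force a new Gaussian elimination. Faster algorithms exist for small integer weights, but their cost grows with the weights. This leads to two questions:

- Can real weights be handled with a truly subcubic number of operations?
- Are real weights harder than polynomially bounded integer weights?

**Related work.** To the best of our knowledge, the best bound that does not depend on the weights is $O(nr^\omega)$, due to Gabow and Xu [9]. For integer weights bounded by $W$, they give a scaling algorithm of cost $\tilde O(nr^{(7-\omega)/(5-\omega)}\log W)$. For $r=\Theta(n)$ and the recently announced bound $\omega\le 9/4$ [18], the two exponents are $3.25$ and about $2.73$. They would still be $3$ and $8/3$ if $\omega=2$. The algorithms of Harvey [12] and of Huang, Kakimura and Kamiyama [13] run in matrix multiplication time, up to a factor at least linear in $W$. Scaling algorithms in oracle models, whose cost depends on $\log W$, are given in [5, 7, 22, 24].

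Our starting point is the algorithm of Gast, Gaujal and Khun [10] for Whittle indices. It performs $n$ Sherman–Morrison updates in an order that is discovered only during the computation. To get below cubic time, it evaluates only the column needed at each step, and it refreshes the whole matrix from time to time by a rectangular product. Lazy updates of this kind also appear in dynamic matrix inversion [20] and in the simplex method [26].

Two obstacles prevent a direct use of this idea here. A matroid intersection algorithm inspects many more rows than it pivots on. Moreover, with real weights the classical algorithms may pivot $\Theta(n^2)$ times.

**Contributions.** Let $\omega(\gamma)$ be the exponent of multiplying an $n\times n^\gamma$ matrix by an $n^\gamma\times n$ matrix. Throughout the paper, $\tau$ is any constant such that
$$\tau>\tfrac12+\omega(\tfrac12).$$
Since $\omega(1/2)<2.0442$ [16], one can take $\tau=2.545$. Better rectangular bounds, such as those of [25], carry over directly.

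Our first contribution is an algorithm of expected cost $O(n^\tau\log(nW))$ for integer weights (Theorem 1). Its combinatorial part is a variant of known methods: the phases come from Gabow and Tarjan [8], the use of two bases from [7, 22], and the topological order from [9]. The gain comes from combining the lazy updates of [10] with random fingerprints [6] and a binary search for exchanges, as in [3].

Our second and main contribution is an algorithm of expected cost $O(n^\tau)$ for arbitrary real weights (Theorem 2). It uses proximity in the manner of Tardos [23], and a compression by random substitution in the manner of [19, 27]. The new point is the choice of the weights to compress. It guarantees that one round makes a $1/\mathrm{polylog}(n)$ fraction of the total possible progress, instead of fixing a single constraint.

The algorithms of [9] are deterministic, whereas ours are randomized. Our bounds depend on $n$ only, so that $O(nr^\omega)$ remains preferable when $r$ is much smaller than $n$.

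**Road map.** Section 2 defines the problem and recalls the results that we use. Section 3 gives a basic algorithm for integer weights, and Section 4 implements it in subcubic time. Section 5 treats real weights. Section 6 extends the result to common independent sets, and Section 7 concludes.

## 2 Matroid intersection and weight splitting

### 2.1 Problem and cost model

Let $\mathbb F$ be a field that is finite or of characteristic zero. An *instance* consists of two matrices $A_1,A_2\in\mathbb F^{r\times n}$ with columns indexed by a set $E$, and of weights $c\in\mathbb R^E$. A *base* of $A_i$ is a set of $r$ indices whose columns are linearly independent. We write $c(B)=\sum_{e\in B}c(e)$, and we look for a common base of maximum weight. Until Section 6, we assume that $1\le r\le n$, that $n\ge2$, and that a common base exists.

We count operations in $\mathbb F$, arithmetic operations and comparisons on weights, and operations on words of $O(\log n)$ bits. We do not study bit lengths. Since $\tau$ is any constant above a threshold, polylogarithmic factors in $n$ can be absorbed in $n^\tau$. Note that $\tau>5/2$.

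Random field elements are drawn uniformly from a set $\mathcal S\subseteq\mathbb F$ of size at least $C_0n^2$, for a large enough constant $C_0$. If $\mathbb F$ is too small, we pass to an extension of degree $O(\log n)$. This preserves the bases and costs a polylogarithmic factor.

### 2.2 Tableaux and exchanges

The *tableau* of a base $B$ of a matrix $A$ is $X=A_B^{-1}A_{E\setminus B}$. Its rows are indexed by $B$ and its columns by $E\setminus B$. A base is *$p$-optimal* if it maximizes $p(B)$ among the bases of $A$. The following facts are classical [21].

- The set $B-u+v$ is a base if and only if $X_{uv}\ne0$.
- The base $B$ is $p$-optimal if and only if $p(u)\ge p(v)$ whenever $X_{uv}\neq0$. In this case, it maximizes $|B\cap S|$ for every level set $S=\{e:p(e)\ge\theta\}$.
- A $p$-optimal base and its tableau can be computed in $O(n^{2.5})$ operations, by sorting the columns and using fast Gaussian elimination [14].

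A *pivot* replaces $B$ by $B-u+v$. If row $u$ is renamed $v$ and column $v$ is renamed $u$, the Sherman–Morrison formula gives the new tableau as a rank-one update:
$$X'=X-\frac1{X_{uv}}\,(X_{:v}-\mathbf e_u)(X_{u:}+\mathbf e_v^\top).\tag{1}$$
Thus row $u$ and column $v$ are multiplied by nonzero scalars outside of the pivot entry. Every other entry $X_{ab}$ decreases by $X_{av}X_{ub}/X_{uv}$.

### 2.3 Weight splitting

A *splitting* of $c$ for a common base $B$ is a decomposition $c=p_1+p_2$ such that $B$ is $p_i$-optimal for $A_i$, for $i=1,2$. We use two known results.

- **Frank [2].** A common base has maximum weight if and only if it has a splitting.
- **Hair, Li, Li and Zhang [11].** There is a Las Vegas algorithm for single-source shortest paths in a directed graph with $m$ real-weighted arcs and no negative cycle. It runs in time $m^{1+o(1)}$ with high probability.

**Lemma 1.** *Given a common base $B$ and weights $c$, one can return in $O(n^{2.5})$ operations either a splitting or "fail". If $B$ has maximum weight, the probability of "fail" is at most $1/4$.*

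*Proof.* Compute the two tableaux of $B$. The vector $p_1$ must satisfy $p_1(v)\le p_1(u)$ for each nonzero entry $(u,v)$ of the first, and $p_1(u)\le p_1(v)+c(u)-c(v)$ for each nonzero entry of the second. These are $O(n^2)$ difference constraints. They are feasible if $B$ is optimal, and a solution is then given by shortest paths from an auxiliary source. Run the algorithm of [11] with a time limit of $O(n^{2.5})$, and check its output. ∎

## 3 Basic algorithm for integer weights

In this section, the weights are integers and are denoted by $w$.

### 3.1 States and elementary operations

A *state* consists of a base $B_1$ of $A_1$, a base $B_2$ of $A_2$, a vector $p\in\mathbb Z^E$ and a linear order $\prec$ on $E$. We always set
$$p_1:=p,\qquad p_2:=w-p+\mathbf 1_{B_1\cap B_2}.$$
The elements of $B_1\setminus B_2$ are the *sources*, and those of $B_2\setminus B_1$ are the *sinks*. A state defines a directed graph on $E$ with two types of arcs:

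- a *1-arc* $u\to v$ of length $p_1(u)-p_1(v)$, when $u\in B_1$, $v\notin B_1$ and $B_1-u+v$ is a base of $A_1$;
- a *2-arc* $v\to u$ of length $p_2(u)-p_2(v)$, when $u\in B_2$, $v\notin B_2$ and $B_2-u+v$ is a base of $A_2$.

No arc enters a source or leaves a sink. Decreasing $p(e)$ by one shortens the arcs leaving $e$ by one and lengthens the arcs entering $e$ by one.

An arc is *tight* if its length is zero. A state is *valid* if all lengths are nonnegative and every tight arc $a\to b$ satisfies $a\prec b$. The first condition says that $B_i$ is $p_i$-optimal for $i=1,2$.

Let $\mathrm{next}(e)$ be the $\prec$-first head of a tight 2-arc leaving $e$. If there is no such arc, it is the $\prec$-first head of a tight 1-arc leaving $e$. If there is none either, it is undefined. We use three operations.

- **Relabel$(e)$** applies when $e$ is not a sink and $\mathrm{next}(e)$ is undefined. It decreases $p(e)$ by one and makes $e$ the first element of $\prec$.
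- **Push$(x)$** applies when $x$ is a source and $y=\mathrm{next}(x)$ is defined. If $y$ is given by a 2-arc, it replaces $B_2$ by $B_2+x-y$ (a *2-push*). Otherwise, it replaces $B_1$ by $B_1-x+y$ and calls Relabel$(x)$ (a *1-push*).
- **Shift** computes the distance $d(e)$ from the set of sources to each $e$, and the least distance $\Delta$ to a sink. With $\bar d=\min(d,\Delta)$, it decreases each $p(e)$ by $\Delta-\bar d(e)$. It then sorts $E$ by increasing $\bar d$, keeping the previous order among ties.

**Lemma 2.** *Consider a valid state.*

1. *Relabel, Push and Shift (when $\Delta<\infty$) lead to a valid state. They create no sink and do not change $p$ on a sink.*
2. *After Shift, a path of tight arcs joins a source to a sink.*
3. *For $a\ne e$, Relabel$(e)$ changes $\mathrm{next}(a)$ only if $\mathrm{next}(a)=e$.*
4. *Let $e_0$ be a source, let $e_\ell$ be a sink, and suppose that $e_{j+1}=\mathrm{next}(e_j)$ for $0\le j<\ell$. If $\ell\ge2$, then after Push$(e_0)$ the element $e_1$ is a source, and $e_{j+1}=\mathrm{next}(e_j)$ still holds for $1\le j<\ell$.*

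*Proof.* The claims on sinks are immediate from the definitions.

*Relabel.* No tight arc leaves $e$ and lengths are integers, so they remain nonnegative. Afterwards no tight arc enters $e$, and all new tight arcs leave $e$, which is first in the order. This proves validity and (3).

*Shift.* An arc $a\to b$ of length $l$ gets the length $l+\bar d(a)-\bar d(b)\ge0$. If this is zero, then $\bar d(a)\le\bar d(b)$, with equality only if the arc was already tight. Hence the new state is valid. A shortest path to a nearest sink becomes tight, which gives (2).

*Push.* Let $x\to y$ be the $i$-arc that is used. First perform the pivot while keeping $p_1$ and $p_2$ fixed. By (1), the $i$-arcs change as follows.

- The arc $x\to y$ is reversed. Each other arc $a\to y$ is replaced by $a\to x$, and each other arc $x\to b$ by $y\to b$, with the same lengths.
- Any other arc $a\to b$ appears or disappears only if $a\to y$ and $x\to b$ were $i$-arcs. Its length is then the sum of their lengths.

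All lengths therefore remain nonnegative. A new tight arc that does not enter $x$ has the form $y\to b$ or $a\to b$, where $x\to b$ and $a\to y$ were tight $i$-arcs. We have $a\prec y$ by validity, and $y\prec b$ by the choice of $y$. So only the tight arcs entering $x$ can violate the order.

Now update $p_2$. In a 2-push, $x$ joins $B_1\cap B_2$, so $p_2(x)$ increases by one and no arc entering $x$ stays tight. If $y\in B_1$, then $p_2(y)$ decreases by one, and no 2-arc leaving $y$ stays tight. In a 1-push, $p_2(y)$ increases by one if $y\in B_2$, which only lengthens arcs. The element $x$ is then in neither base, and no tight 2-arc leaves it. Hence Relabel$(x)$ applies, and it removes the tight arcs entering $x$. In both cases the state is valid.

*Proof of (4).* The element $e_1$ is not a sink, so the push makes it a source. For $j\ge2$ we have $e_1\prec e_j$, so there was no tight arc $e_j\to e_1$. By the description above, the tight arcs leaving $e_j$ are unchanged.

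It remains to consider $e_1$. For a 1-push, $e_1$ was in neither base, so $e_1\to e_2$ is a 2-arc. The 2-arcs leaving $e_1$ are unchanged and have priority. For a 2-push, $e_1$ was in both bases, so $e_1\to e_2$ is a 1-arc. The 1-arcs are unchanged, and no 2-arc leaving $e_1$ is tight. ∎

### 3.2 Overview of the algorithm

One scale starts from a vector $p^0\in\mathbb Z^E$. Let $D_0$ be the maximum of $p^0$ over the bases of $A_1$, plus the maximum of $w-p^0$ over the bases of $A_2$. We require that
$$D_0\le w(B^0)+3r\quad\text{for some common base }B^0.\tag{2}$$

> **Algorithm 1** (one scale)
>
> 1. Set $p:=p^0$. Take a $p^0$-optimal base $B_1$ of $A_1$ and a $(w-p^0)$-optimal base $B_2$ of $A_2$. Order $E$ with $B_1$ first and the sinks last.
> 2. While $B_1\ne B_2$, perform a *phase*: call Shift, then call Search$(s)$ once for each source $s$.
>
> **Search$(s)$.** Start with a stack that contains $s$. While it is not empty, let $e$ be its top.
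>
> - If $e$ is a sink, call Push on the other elements of the stack, from bottom to top, and stop.
> - Otherwise, if $\mathrm{next}(e)$ is defined, put it on the stack.
> - Otherwise, call Relabel$(e)$ and remove $e$ from the stack.

The initial state is valid. Indeed, adding $\mathbf 1_{B_1\cap B_2}$ keeps $B_2$ optimal and leaves no tight arc entering $B_1$. Every tight arc thus goes from $B_1$ to its complement, or ends in a sink.

By Lemma 2(3), each element of the stack is the image under $\mathrm{next}$ of the one below it. By Lemma 2(4), the pushes are legal. A search therefore either relabels $s$, or removes $s$ from the sources together with one sink. It does not affect the status of the other sources.

### 3.3 Correctness and number of pivots

**Lemma 3.** *Under (2), Algorithm 1 stops after $O(\sqrt r)$ phases, in a valid state with $B_1=B_2$. Each phase makes $O(n)$ relabels, pushes and evaluations of $\mathrm{next}$. The total number of pushes is $O(r\log 2r)$.*

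*Proof.* Let $h=p^0-p\ge0$ and $D=p_1(B_1)+p_2(B_2)$. Since $h$ vanishes on the sinks,
$$D=p^0(B_1)+(w-p^0)(B_2)+|B_1\cap B_2|-h(B_1\setminus B_2)\le D_0+r-h(B_1\setminus B_2).$$
The optimality of $B_1$ and $B_2$ gives $D\ge p_1(B^0)+p_2(B^0)\ge w(B^0)$. With (2), we obtain
$$h(B_1\setminus B_2)\le4r\qquad\text{and}\qquad D\le D_0+r.\tag{3}$$
In particular $\Delta<\infty$ in each Shift. Otherwise, we could decrease $p$ by $4r+1$ on all elements reachable from the sources while keeping the lengths nonnegative, which contradicts (3).

*Number of phases.* Between two phases, all sources have the same value of $h$, and each phase increases it by at least one. By (3), at most $2\sqrt r$ sources remain after $\lceil2\sqrt r\rceil$ phases.

Moreover, each phase removes a source. To see this, take the tight path of Lemma 2(2). Before the first push of the phase, no element of this path is relabeled, because the first one to be relabeled would still have a tight arc to its successor. The source of the path is searched in this phase, so a push must occur.

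*Work in a phase.* A relabeled element moves ahead of all sources that remain to be searched, and ahead of the current one. Tight arcs go forward, so it is not visited again in the phase. There are thus at most $n$ relabels. Along a stack, 1-pushes and 2-pushes alternate, and each 1-push contains a relabel. Hence there are $O(n)$ pushes. Each element put on the stack is relabeled, is pushed, or is the sink that ends a search. This bounds the number of evaluations of $\mathrm{next}$.

*Number of pushes.* A 2-push increases $D$ by one, and a 1-push does not decrease it. Decreasing $p(e)$ by one decreases $D$ by one if $e$ is a source, and leaves it unchanged if $e$ is in both bases or in neither. By (3), at most $4r/k$ sources see their value of $h$ go from $k-1$ to $k$. Initially $D\ge D_0$, and $D\le D_0+r$ at all times. The number of 2-pushes is therefore at most $r+\sum_{k=1}^{4r}4r/k$. By alternation, the number of 1-pushes exceeds it by at most $r$. ∎

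**Lemma 4.** *If $w$ is integer and $\|w\|_\infty\le W$ with $W\ge1$, then $O(\log(nW))$ calls to Algorithm 1 give a common base of maximum weight.*

*Proof.* Add $W$ to all weights, multiply them by $r+1$, and reveal their bits from the most significant one. At the first scale the weights are in $\{0,1\}$, and $p^0=0$ satisfies (2).

Suppose that a scale with weights $w'$ ends with the common base $B^0$ and the vectors $p_1',p_2'$. The next weights satisfy $2w'\le w\le2w'+1$. Take $p^0=2p'_1$. Then $w-p^0\le2p_2'+1$ coordinatewise, so that
$$D_0\le2p_1'(B^0)+2p_2'(B^0)+r=2w'(B^0)+3r\le w(B^0)+3r.$$

Let $B$ be the output of the last scale. Every common base $B'$ satisfies
$$w(B')\le p_1(B')+p_2(B')\le p_1(B)+p_2(B)=w(B)+r.$$
As the weights are multiples of $r+1$, the base $B$ is optimal. ∎

## 4 The subcubic algorithm for integer weights

### 4.1 Main idea: postponing the rank-one updates

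Applying (1) at every push costs $O(n^3\log n)$ operations per scale. Following [10], we instead store each tableau in the form
$$X=X^0-UV,$$
where $U$ has at most $K=\lceil\sqrt n\rceil$ columns. One row or column of $X$ is then obtained in $O(nK)$ operations. A pivot computes the row and the column that appear in (1), and appends one column to $U$ and one row to $V$.

A *refresh* replaces $X^0$ by $X^0-UV$ and empties $U$ and $V$, at a cost of $n^{\omega(1/2)+o(1)}$. We refresh when $U$ has $K$ columns, and also before each Shift. Shift can then run Dijkstra's algorithm on the explicit tableaux in $O(n^2)$ operations.

### 4.2 Searching a row without computing it

A scale evaluates $\mathrm{next}$ up to $O(n^{3/2})$ times, so we cannot afford to compute a row each time. We describe the search for 1-arcs. For 2-arcs, apply it to the transpose of the second tableau, with $p_2$ in place of $p_1$.

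At the start of the scale, draw a random coefficient $\rho_b\in\mathcal S$ for each column position $b$. Keep the columns at the leaves of a balanced search tree, sorted by $p_1$ and then by $\prec$. Each node stores the sum of the vectors $\rho_bV_{:b}$ over the leaves below it. Moving a leaf costs $O(K\log n)$, appending a row to $V$ costs $O(n)$, and rebuilding the tree after a refresh or a Shift costs $O(n\log n)$.

For a row $a$ and an interval $I$ of leaves, we have
$$\sum_{b\in I}\rho_bX_{ab}=\sum_{b\in I}\rho_bX^0_{ab}-U_{a:}\sum_{b\in I}\rho_bV_{:b}.$$
The right-hand side can be evaluated in $O(n+K\log n)$ operations. We declare that row $a$ vanishes on $I$ if the result is zero. For a row and an interval that do not depend on $\rho$, this test errs with probability at most $1/|\mathcal S|$.

The columns $b$ with $p_1(b)=p_1(a)$ form an interval. A binary search over its prefixes finds the first nonzero entry with $O(\log n)$ tests. Hence $\mathrm{next}$ costs $O(n\log n)$ operations.

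### 4.3 Complexity

**Theorem 1.** *For integer weights with $\|w\|_\infty\le W$, where $W\ge1$, a Las Vegas algorithm finds a common base of maximum weight in $O(n^\tau\log(nW))$ expected operations.*

*Proof.* Consider one scale, and suppose first that no test errs. By Lemma 3, the costs are as follows.

- The initialization and the $O(\sqrt n)$ calls to Shift cost $O(n^{2.5})$.
- The $O(n^{1.5})$ evaluations of $\mathrm{next}$ and moves of leaves cost $O(n^{2.5}\log n)$.
- The $O(n\log n)$ pivots cost $O(n^{2.5}\log n)$.
- The $O(\sqrt n\log n)$ refreshes cost $n^{1/2+\omega(1/2)+o(1)}$.

The total is $O(n^\tau)$. The error-free execution does not depend on $\rho$, and it makes $O(n^{1.5}\log n)$ tests. By a union bound, the actual execution coincides with it with probability at least $1/2$.

We stop the scale if it exceeds its time bound or attempts an illegal operation. At its end, we check from scratch that $B_1=B_2$ is a common base and that it is $p_1$-optimal and $p_2$-optimal. In case of failure, we repeat the scale. Lemma 4 uses only the properties that are checked, and the theorem follows. ∎

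## 5 The subcubic algorithm for real weights

### 5.1 Main idea: solving the largest weights on a small block

Real weights may have about $n$ very different orders of magnitude, and we cannot call Theorem 1 for each of them. We therefore proceed in rounds.

A round computes one inverse matrix and extracts the block indexed by the elements of largest weight, which we call *terminals*. This block defines a small instance, which is solved recursively. One integer problem then deals with the weights that are near the threshold.

Progress is recorded in two partitions $\mathcal P_1,\mathcal P_2$ of $E$, both initially equal to $\{E\}$. We maintain the following property: in a tableau of $A_i$, an entry is zero whenever its row and its column are in different blocks of $\mathcal P_i$. By (1), this does not depend on the base. It implies that all bases of $A_i$ have the same number of elements in each block.

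Two weight vectors are *equivalent* if their difference is $f_1+f_2$, where $f_i$ is constant on each block of $\mathcal P_i$. Equivalent weights have the same optimal common bases.

### 5.2 Instances with few nonzero weights

For $Z\subseteq E$, a *trace* is a set of the form $B\cap Z$, where $B$ is a common base.

**Lemma 5.** *Let $Z\subseteq E$. A common base of maximum weight for $c\mathbf 1_Z$ and a splitting for it can be computed in $O(n^\tau)$ expected operations, plus at most two calls in expectation to an exact algorithm on instances with $2|Z|$ elements.*

*Proof.* If $Z=\emptyset$, use Theorem 1 with zero weights. Otherwise, consider the polynomial given by the Cauchy–Binet formula:
$$f(x)=\det\big(A_1\operatorname{diag}(x)A_2^\top\big)=\sum_{B}\det(A_{1,B})\det(A_{2,B})\prod_{e\in B}x_e .$$
For $Y\subseteq Z$, let $f_Y$ be the coefficient of $\prod_{e\in Y}x_e$ when $f$ is viewed as a polynomial in the variables of $Z$. It is a polynomial in the other variables, and it is nonzero exactly when $Y$ is a trace.

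Draw $\xi\in\mathcal S^E$ and let $G=A_1\operatorname{diag}(\xi)A_2^\top$. If $G$ is singular, start again. Otherwise, compute
$$N=A_{2,Z}^\top G^{-1}A_{1,Z},\qquad Q=I-\operatorname{diag}(\xi_Z)N.$$
When $x$ equals $\xi$ outside of $Z$, the matrix determinant lemma gives
$$f(x)=\det(G)\det\big(I+\operatorname{diag}(x_Z-\xi_Z)N\big)=\det(G)\det\big(Q+\operatorname{diag}(x_Z)N\big).$$
The determinant is linear in each row. Hence $f_Y(\xi)\ne0$ if and only if the rows $N_{e:}$ for $e\in Y$ and $Q_{e:}$ for $e\in Z\setminus Y$ are linearly independent.

The small instance has two elements $e^+,e^-$ for each $e\in Z$, of weights $c(e)$ and $0$. In its first matrix, their columns are $N_{e:}^\top$ and $Q_{e:}^\top$. In its second matrix, both are the unit vector $\mathbf e_e$. Its common bases correspond to the sets $Y$ with $f_Y(\xi)\neq0$, and have weight $c(Y)$. There is at least one, because $f(\xi)\ne0$.

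Solve the small instance, and let $Y$ be the trace obtained. Theorem 1, with weights $1$ on $Y$, $-1$ on $Z\setminus Y$ and $0$ elsewhere, gives a common base $B$ with $B\cap Z=Y$. Apply Lemma 1 to $B$ and $c\mathbf 1_Z$, and start again if it fails.

Fix a trace $Y^*$ of maximum weight. By the Schwartz–Zippel lemma, both $f(\xi)$ and $f_{Y^*}(\xi)$ are nonzero with probability at least $1-2n/|\mathcal S|\ge3/4$. In that case $B$ is optimal. Each attempt thus succeeds with probability at least $9/16$. ∎

### 5.3 Refining the partitions

**Lemma 6.** *Let $\varepsilon>0$ and $\|c-\tilde c\|_\infty\le\varepsilon$. Let $B$ be a common base with a splitting $\tilde c=p_1+p_2$. In $O(n^{2.5})$ operations, one can compute new $r\times n$ matrices, refinements of $\mathcal P_1,\mathcal P_2$ and weights $c'$ such that:*

1. *the property of Section 5.1 holds, and $c'$ is equivalent to $c$ for the new partitions;*
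2. *the set of optimal common bases is unchanged;*
3. *$\|c'\|_\infty\le3n^2\varepsilon$.*

*Proof.* For $i=1,2$, sort $E$ by $p_i$ and cut it into *layers* wherever two consecutive values differ by more than $n\varepsilon$. Let $X$ be the tableau of $B$ in $A_i$. Replace $A_i$ by $[\,I\ \ X'\,]$, where $X'$ keeps only the entries of $X$ whose row and column are in the same layer. Replace $\mathcal P_i$ by its common refinement with the layers.

Define $c'(e)$ by subtracting from $c(e)$, for $i=1,2$, the least value of $p_i$ on the layer of $e$. This gives (1). It also gives (3), since $p_i$ varies by at most $n^2\varepsilon$ on a layer.

As $B$ is $p_i$-optimal, the matrix $[\,I\ \ X\,]$ is block triangular with respect to the layers. The bases of the new matrix are therefore exactly the old bases that have as many elements as $B$ in every layer. To prove (2), it suffices to show that every common base $B^*$ that is optimal for $c$ is of this kind.

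From $c(B^*)\ge c(B)$, we get
$$\sum_{i=1,2}\big(p_i(B)-p_i(B^*)\big)=\tilde c(B)-\tilde c(B^*)\le n\varepsilon,$$
and both terms of the sum are nonnegative. With $S_\theta=\{e:p_i(e)\ge\theta\}$, we have
$$p_i(B)-p_i(B^*)=\int_{\mathbb R}\big(|B\cap S_\theta|-|B^*\cap S_\theta|\big)\,d\theta .$$
The integrand is a nonnegative integer, and it is constant on the gap between two consecutive layers. This gap is longer than $n\varepsilon$, so the integrand vanishes on it. Hence $B^*$ has as many elements as $B$ in each layer. ∎

### 5.4 Choosing the terminals

A weight may be large only because a poor representative was chosen among the equivalent vectors. We need terminals together with a proof that many weights are large in every representative.

Let $\Gamma$ be the bipartite multigraph whose nodes are the blocks of $\mathcal P_1$ and of $\mathcal P_2$, in which each $e\in E$ is an edge between its two blocks. The *imbalance* of a cycle of $\Gamma$ is the absolute value of the alternating sum of its weights. Equivalent weights give the same imbalances. Set
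$$L=\lceil\log_2n\rceil,\qquad\beta=(1500L^2)^{-2},\qquad J=\lceil\beta^2n/(5L)\rceil .$$

**Lemma 7.** *In $O(n^2)$ operations, one can compute weights $c'$ equivalent to $c$, a set $Z$ with $|Z|\le2\beta n$ and a number $\delta\ge0$ such that:*

1. *$|c'(e)|\le\delta$ for all $e\notin Z$;*
2. *if $\delta>0$, then $\Gamma$ has $J$ edge-disjoint cycles of imbalance at least $\delta$.*

*Proof.* We make up to $J$ iterations, each of which deletes one cycle from a copy of $\Gamma$.

Iteration $j$ first partitions the nodes of the remaining graph by ball growing [1]. Pick an unassigned node and grow a breadth-first ball among the unassigned nodes. Continue as long as the number of edges from the ball to other unassigned nodes exceeds $\beta$ times the number of edges inside the ball. The ball then becomes a cluster.

At most $\beta n$ edges join different clusters. After the first growth step the ball contains an edge, and each further step multiplies its number of edges by more than $1+\beta$. The radius is thus at most $1+\log_{1+\beta}n\le1+L/\beta$.

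Next, choose weights $c_j$ equivalent to $c$ that vanish on the breadth-first trees of the clusters. This is done by fixing one constant per node, from the roots to the leaves. Let $Z_j$ consist of the edges between clusters and of the edges deleted earlier. Let $\delta_j$ be the maximum of $|c_j|$ outside of $Z_j$, with the convention that an empty maximum is $0$.

If $\delta_j=0$, stop. Otherwise, the maximum is attained by a non-tree edge inside a cluster. Its fundamental cycle has imbalance $\delta_j$ and at most $5L/\beta$ edges. Delete the edges of this cycle.

Return $(c_j,Z_j,\delta_j)$ for an iteration that minimizes $\delta_j$. At most $(J-1)\cdot5L/\beta\le\beta n$ edges were deleted before it, so $|Z_j|\le2\beta n$. Property (1) holds by definition, and the deleted cycles give (2). Each iteration costs $O(n)$. ∎

### 5.5 Detailed algorithm

> **Algorithm 2** (real weights)
>
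> Set $\mathcal P_1=\mathcal P_2=\{E\}$ and repeat the following *round*.
>
> 1. Apply Lemma 7. Replace $c$ by the equivalent weights, and let $Z$ and $\delta$ be the other outputs.
> 2. Apply Lemma 5 to get an optimal common base $B$ and a splitting for $c\mathbf 1_Z$. The small instances are solved by Algorithm 2.
> 3. If $\delta=0$, return $B$.
> 4. Apply Lemma 6 with $\tilde c=c\mathbf 1_Z$ and $\varepsilon=\delta$. Update the matrices, the partitions and $c$.
> 5. Set $\eta=\delta/(4n^3)$ and $w=\lfloor c/\eta\rfloor$. Find an optimal common base for $w$ by Theorem 1, and a splitting of $\eta w$ by repeating Lemma 1.
> 6. Apply Lemma 6 with $\tilde c=\eta w$ and $\varepsilon=\eta$. Update the matrices, the partitions and $c$.

After Step 4, we have $\|c\|_\infty\le3n^2\delta$. Hence $\|w\|_\infty\le12n^5$, and each $w(e)$ can be found by binary search with $O(\log n)$ comparisons.

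**Lemma 8.** *Algorithm 2 makes at most $11L^2/\beta^2$ rounds, not counting those of the recursive calls.*

*Proof.* Let $C_i(e)$ be the block of $\mathcal P_i$ that contains $e$, and let
$$\Phi=\sum_{i=1,2}\ \sum_{e\in E}\log_2|C_i(e)|.$$
We have $0\le\Phi\le2nL$. We show that each round with $\delta>0$ decreases $\Phi$ by at least $J$. This bounds the number of rounds by $2nL/J+1\le11L^2/\beta^2$.

Call the blocks at the start of the round *old*, and those at its end *new*. In each old block, select one new block of largest size. Let $F$ be the set of elements that lie outside of the selected block in at least one of the two partitions. A new block that is not selected has at most half the size of its old block. Hence $\Phi$ decreases by at least $|F|$.

Let $c^{\mathrm{old}}$ be the weights after Step 1, and $c^{\mathrm{new}}$ the weights after Step 6. By Lemma 6, we have $c^{\mathrm{old}}-c^{\mathrm{new}}=f_1+f_2$ with $f_i$ constant on the new blocks of $\mathcal P_i$, and
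$$\|c^{\mathrm{new}}\|_\infty\le3n^2\eta=\frac{3\delta}{4n}.$$

Consider a cycle of the old graph $\Gamma$ that avoids $F$. Its two edges at any node belong to the selected block of that node. The contributions of $f_1$ and $f_2$ to its alternating sum therefore cancel. Its imbalance for $c^{\mathrm{old}}$ is then equal to its imbalance for $c^{\mathrm{new}}$, which is at most $3\delta/4$.

It follows that each of the $J$ edge-disjoint cycles of Lemma 7 meets $F$. Thus $|F|\ge J$. ∎

**Theorem 2.** *For arbitrary real weights, Algorithm 2 returns a common base of maximum weight in $O(n^\tau)$ expected operations. In particular, $O(n^{2.545})$ expected operations suffice.*

*Proof.* The recursive calls have at most $4\beta n<n$ elements, so we argue by induction on $n$. Steps 1, 4 and 6 preserve the set of optimal common bases. When $\delta=0$, we have $c=c\mathbf 1_Z$, so the returned base is optimal.

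Apply the previous results with an exponent slightly smaller than $\tau$. By Lemma 8 there are $O(L^{10})$ rounds. The expected cost outside of the recursive calls is thus at most $C_1n^\tau$, for some constant $C_1$.

Suppose that an instance with $n'<n$ elements costs at most $2C_1(n')^\tau$ in expectation. Each round makes at most two recursive calls in expectation. Since $\tau>5/2$ and $4\beta<1$, their total expected cost is at most
$$\frac{22L^2}{\beta^2}\,(4\beta)^{5/2}\cdot2C_1n^\tau=704L^2\sqrt\beta\cdot2C_1n^\tau\le C_1n^\tau .$$
The expected cost for $n$ elements is therefore at most $2C_1n^\tau$, which completes the induction. ∎

## 6 Extension to common independent sets

We now drop the assumption that a common base exists. A *common independent set* is a set of indices whose columns are linearly independent in both matrices.

**Corollary 3.** *Given two matrices with $n$ columns and at most $n$ rows, and real weights, a common independent set of maximum weight can be found in $O(n^\tau)$ expected operations.*

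*Proof.* Pad with zero rows so that both matrices have $r\le n$ rows. Add elements $a_j,b_j,\bar b_j$ of weight zero, for $1\le j\le r$. We define two block diagonal matrices with $2r$ rows.

- The first has the block $[\,A_1\ \ I\,]$ on $E\cup\{a_j\}_j$, and the block $[\,I\ \ I\,]$ on $\{b_j\}_j\cup\{\bar b_j\}_j$.
- The second has the block $[\,A_2\ \ I\,]$ on $E\cup\{b_j\}_j$, and an $r\times2r$ Vandermonde block with distinct nodes on $\{a_j\}_j\cup\{\bar b_j\}_j$.

The restriction to $E$ of a common base is a common independent set. Conversely, let $Y$ be a common independent set. Complete it by $r-|Y|$ elements $a_j$ to a base of $[\,A_1\ \ I\,]$, and by $r-|Y|$ elements $b_j$ to a base of $[\,A_2\ \ I\,]$. Add $\bar b_j$ for each of the $|Y|$ unused $b_j$. Exactly $r$ columns of the Vandermonde block are then chosen, so we obtain a common base of the same weight. Theorem 2 applies to this instance, which has at most $4n$ elements. ∎

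With unit weights, the corollary also decides whether the original matrices have a common base.

## 7 Conclusion

We have shown that weighted linear matroid intersection with real weights can be solved in $O(n^{2.545})$ expected operations. The bound becomes $n^{2.5+o(1)}$ if $\omega(1/2)=2$. The reduction of Section 5 loses only a polylogarithmic factor, so real weights cost essentially as much as polynomially bounded integers in our algorithm.

Three questions remain open: whether the same bound holds deterministically, whether it can be refined to about $nr^{3/2}$ when the rank is small, and whether it extends to weighted linear matroid parity.

## References

1. B. Awerbuch. Complexity of network synchronization. *J. ACM* 32, 1985.
2. A. Frank. A weighted matroid intersection algorithm. *J. Algorithms* 2, 1981.
3. D. Chakrabarty, Y. T. Lee, A. Sidford, S. Singla, S. C. Wong. Faster matroid intersection. *FOCS*, 2019.
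4. J. Edmonds. Matroid intersection. *Ann. Discrete Math.* 4, 1979.
5. A. Ene, H. L. Nguyen. A faster scaling algorithm for maximum weight matroid intersection. arXiv:2611.15822, 2026.
6. R. Freivalds. Probabilistic machines can use less running time. *IFIP Congress*, 1977.
7. S. Fujishige, X. Zhang. An efficient cost scaling algorithm for the independent assignment problem. *J. Oper. Res. Soc. Japan* 38, 1995.
8. H. N. Gabow, R. E. Tarjan. Faster scaling algorithms for network problems. *SIAM J. Comput.* 18, 1989.
9. H. N. Gabow, Y. Xu. Efficient theoretic and practical algorithms for linear matroid intersection problems. *J. Comput. Syst. Sci.* 53, 1996.
10. N. Gast, B. Gaujal, K. Khun. Testing indexability and computing Whittle and Gittins index in subcubic time. arXiv:2203.05207, 2022.
11. I. M. Hair, G. Z. Li, J. Li, J. Zhang. Bellman-Ford in almost-linear time. arXiv:2607.19346, 2026.
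12. N. J. A. Harvey. An algebraic algorithm for weighted linear matroid intersection. *SODA*, 2007.
13. C.-C. Huang, N. Kakimura, N. Kamiyama. Exact and approximation algorithms for weighted matroid intersection. *Math. Program.* 177, 2019.
14. O. H. Ibarra, S. Moran, R. Hui. A generalization of the fast LUP matrix decomposition algorithm and applications. *J. Algorithms* 3, 1982.
15. E. L. Lawler. Matroid intersection algorithms. *Math. Program.* 9, 1975.
16. F. Le Gall, F. Urrutia. Improved rectangular matrix multiplication using powers of the Coppersmith–Winograd tensor. *SODA*, 2018.
17. K. Murota. *Matrices and Matroids for Systems Analysis.* Springer, 2000.
18. OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, 2026.
19. L. Lovász. On determinants, matchings, and random algorithms. *FCT*, 1979.
20. P. Sankowski. Dynamic transitive closure via dynamic matrix inverse. *FOCS*, 2004.
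21. A. Schrijver. *Combinatorial Optimization: Polyhedra and Efficiency.* Springer, 2003.
22. M. Shigeno, S. Iwata. A dual approximation approach to weighted matroid intersection. *Oper. Res. Lett.* 18, 1995.
23. É. Tardos. A strongly polynomial minimum cost circulation algorithm. *Combinatorica* 5, 1985.
24. T.-W. Tu. Subquadratic weighted matroid intersection under rank oracles. *ISAAC*, 2022.
25. P. Uznański. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494, 2026.
26. J. van den Brand. Unifying matrix data structures: simplifying and speeding up iterative algorithms. *SOSA*, 2021.
27. M. Wahlström. Abusing the Tutte matrix: an algebraic instance compression for the K-set-cycle problem. *STACS*, 2013.
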